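\documentclass[reqno]{amsart}
\usepackage[scale=0.75,centering,headheight=14pt]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,stmaryrd}
\usepackage[citecolor=blue,colorlinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G(N,m)}
\newcommand{\eps}{\varepsilon}
\newcommand{\BB}{\mathbf B}
\newcommand{\bA}{\mathbb A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\sT}{\mathsf T}
\newcommand{\sK}{\mathsf K}
\newcommand{\sa}{\mathsf a}
\newcommand{\se}{\mathsf e}
\newcommand{\sh}{\mathsf h}
\newcommand{\weak}{\overset{*}{\rightharpoonup}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
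\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{Teo}{Theorem}[section]
\newtheorem{lemma}[Teo]{Lemma}
\newtheorem{prop}[Teo]{Proposition}
\newtheorem{Cor}[Teo]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Teo]{Definition}
\newtheorem{remark}[Teo]{Remark}
\numberwithin{equation}{section}

\title{Allard regularity under the atomic condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Allard's regularity theorem, in any codimension, for anisotropic integrands of class $C^{2,\alpha}$ that satisfy the atomic condition and the Legendre--Hadamard condition. The latter is necessary for our estimate. Earlier results rest on a Caccioppoli inequality, which is equivalent to the quadratic exposed condition, and we show by an example that this condition is strictly more restrictive. Our theorem allows real multiplicities, gives the sharp H\"older exponent, and is stable under $C^2$ perturbations of the integrand. In particular it also applies to some integrands that violate the atomic condition. As a consequence, an $m$-dimensional Lipschitz graph with anisotropic mean curvature in $L^p$, $p>m$, is of class $C^{1,1-m/p}$ outside a closed set of Hausdorff dimension strictly less than $m$.
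\end{abstract}

\maketitle

\section{Introduction}

By the regularity theorem of W. Allard \cite{All72}, a rectifiable $m$-varifold with density at least one and small mean curvature in $L^p$, $p>m$, is a $C^{1,1-m/p}$ graph wherever it is close to a plane of multiplicity one. The classical proof uses the monotonicity formula, which is not available \cite{All74} for an anisotropic energy
\[
\Sigma_\Psi(V)=\int_\Gamma\Psi(T_z\Gamma)\theta(z)\,d\mathcal H^m(z),\qquad V=(\Gamma,\theta).
\]
The problem of extending the theorem to such energies is raised in \cite{DLDPKT}. In codimension one, Allard \cite{All86} solved it for uniformly convex integrands, assuming a lower bound on the density ratios.

In higher codimension the basic ellipticity notion is the atomic condition (AC) of G. De Philippis, A. De Rosa and F. Ghiraldin \cite{DDG}. It is equivalent to the validity of the rectifiability theorem, and for hypersurfaces it amounts to strict convexity. After the works \cite{DPP,GR,FT}, De Philippis, L. Gennaioli, A. Pigati and F. Rindler \cite{DGPR} proved that its first half, (AC1), implies the Michael--Simon inequality, and hence the lower density bound.

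Regularity has so far required more than (AC). De Rosa and R. Tione \cite{DRT} introduced the uniform scalar atomic condition (USAC), derived from it a Caccioppoli inequality, and proved that Lipschitz graphs with $\Psi$-mean curvature in $L^p$ are regular outside a closed null set. J. Jakimiuk, S. Kolasi\'nski and M. Le\'sniak relaxed (USAC) to the quadratic exposed condition (QEC). They also showed that, for $C^2$ integrands, the Caccioppoli inequality for general varifolds holds \emph{if and only if} (QEC) does \cite[Theorem 1.2]{JKL}. Under (QEC), De Rosa, B. Firester and R. Tsiamis \cite[Theorem 1.1]{DFT} then proved Allard's theorem for integral varifolds, with some H\"older exponent below $\frac12(1-\frac mp)$. As far as we know, this is the best result to date.

The purpose of this paper is to dispense with the Caccioppoli inequality, and to prove the theorem under (AC) and the Legendre--Hadamard condition (LH). The definitions are in Section \ref{s:prelim}. Throughout,
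\[
m\ge2,\qquad n\ge 1,\qquad N=m+n,\qquad m<p<\infty,\qquad \gamma:=1-\frac mp,
\]
and $\Psi:\G\to(0,\infty)$ satisfies one of the following assumptions:
\begin{itemize}
\item[(E1)] $\Psi\in C^{2,\alpha}$ for some $\alpha\in(0,1)$, and $\Psi$ satisfies (AC) and (LH);
\item[(E2)] $\Psi\in C^2$ and $\Psi$ satisfies (QEC).
\end{itemize}
The main case is (E1). We include (E2), which takes a few more lines, so that the integrands of \cite{DRT,DFT} are covered as well.

\begin{introtheorem}\label{A}
Let $\Psi$ satisfy (E1) or (E2), and let $\sigma\in(0,1)$. There are $\eps,C>0$, depending only on $\Psi,p,\sigma$, with the following property. Let $\|\Phi-\Psi\|_{C^2}\le\eps$. Let $V=(\Gamma,\theta)$ be a rectifiable $m$-varifold in the unit ball $\BB_1\subset\R^N$ with $\theta\ge1$, $0\in\spt\|V\|$ and $\Phi$-mean curvature $H$. Suppose that, for some $P\in\G$,
\[
\|V\|(\BB_1)\le(2-\sigma)\omega_m,\qquad
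\mathcal E:=\Big(\int_{\BB_1}|P^\perp z|^2\,d\|V\|\Big)^{1/2}+\|H\|_{L^p(\|V\|)}\le\eps .
\]
Then $\spt\|V\|$ coincides in $\BB_{1/2}$ with the graph of a map $u:P\cap\BB_{1/2}\to P^\perp$, and
\begin{equation}\label{mainest}
\|u\|_{C^{1,\gamma}}\le C\mathcal E .
\end{equation}
\end{introtheorem}

For a $C^{2,\alpha}$ integrand satisfying (AC), this conclusion holds if and only if (LH) does, see Remark \ref{r:LH}. For Lipschitz graphs we obtain the following improvement of \cite[Theorem A]{DRT}. It enlarges the class of integrands, identifies the H\"older exponent and reduces the singular set.

\begin{introtheorem}\label{B}
Let $\Psi$ satisfy (E1) or (E2), let $\Omega\subset\R^m$ be open, and let $u:\Omega\to\R^n$ be an $L$-Lipschitz map whose graph has $\Psi$-mean curvature in $L^p$. Then $u\in C^{1,\gamma}_{\rm loc}(\Omega\setminus\Sigma)$, where $\Sigma$ is relatively closed and
\[
\dim_{\mathcal H}\Sigma\le m-\delta,\qquad\delta=\delta(\Psi,p,L)>0 .
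\]
\end{introtheorem}

The dimension bound comes from porosity, as in the work of J. Kristensen and G. Mingione \cite{KM} on Lipschitz minimizers.

Our last result shows that (E1) does go beyond the range of the Caccioppoli inequality. Let $\omega$ be the standard K\"ahler form of $\R^4$, and let $\omega(T)$ be its value, defined up to sign, on an orthonormal basis of a $2$-plane $T$.

\begin{introtheorem}\label{C}
Let $\Psi_\lambda(T):=\sqrt{1+\lambda\,\omega(T)^2}$ on $\mathbb G(4,2)$. The analytic integrand $\Psi_1$ satisfies (AC) and (LH), but not (QEC). For every $\lambda>1$, $\Psi_\lambda$ violates (AC).
\end{introtheorem}

Theorem \ref{A} applies to $\Phi=\Psi_\lambda$ when $\lambda>1$ is close to $1$. Thus Allard's regularity theorem holds for some integrands for which his rectifiability theorem fails.

\medskip
Let us describe the proof. Our substitute for the Caccioppoli inequality is Theorem \ref{t:noconc}: near a plane, the tilt excess cannot concentrate on a small set where the varifold is steep. Suppose it does. We locate a region in which the steep part has, on average, the stress of a thin layer across which the surface makes a step. A plane together with such a layer has total stress of rank at most $m$. By (AC), the average must then lie on the boundary of a convex cone generated by the stresses of the planes involved. This confines the steep planes to a proper face of that cone. We repeat the argument in the face, and after finitely many steps no steep plane is left.

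The first part of this argument is close in spirit to the theorem of Gennaioli and Rindler \cite{GR}, by which concentrations under a differential constraint decompose into pieces with barycenter in the wave cone. Our normalized stresses need not be bounded in $L^1$, so we argue directly. We use the weak type argument of Allard's strong constancy lemma \cite{All86} and of De Philippis and Rindler \cite{DPR}. The study of (AC) through supporting hyperplanes is developed in \cite{JKL}. The surrounding scheme of Lipschitz approximation and excess decay is Allard's, see also \cite{DRT,DFT}. The lower density bound is taken from \cite{DGPR}.

We leave two questions open. We do not know whether $C^{2,\alpha}$ can be replaced by $C^2$ in (E1); the H\"older continuity is used only in \eqref{gbound}. We also do not know the optimal dimension in Theorem \ref{B}.

\medskip
Section \ref{s:prelim} collects the notation and the linear estimates. Section \ref{s:flat} contains the Lipschitz approximation. In Section \ref{s:conc} we exclude concentration of the tilt. Theorems \ref{A} and \ref{B} are proved in Section \ref{s:reg}, and Theorem \ref{C} in Section \ref{s:ex}.

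\section{Preliminaries and notation}\label{s:prelim}

\subsection{General notation}
We write $z=(x,y)\in\R^m\times\R^n$ and $\pi(z)=x$. Open balls are denoted by $B_r(x)$ in $\R^m$ and by $\BB_r(z)$ in $\R^N$, and $C_r(x):=B_r(x)\times\R^n$. The center is omitted when it is the origin. Planes in $\G$ are identified with orthogonal projections. We reserve the letter $S$ for $\R^m\times\{0\}$, and $T_X$ is the graph of $X\in\R^{n\times m}$.

The Lebesgue measure of a set $A$ is $|A|$, and $\omega_m=|B_1|$. For a vector measure $\nu$ on $\R^m$, $\|\nu\|$ is its total mass and $\nu(\psi)=\int\psi\,d\nu$. We fix a smooth, radially nonincreasing $\varphi\ge0$ on $\R^m$ with $\{\varphi>0\}=B_1$ and $\int\varphi=1$, and set $\varphi_r=r^{-m}\varphi(\cdot/r)$.

\subsection{Varifolds and ellipticity conditions}
A rectifiable varifold $V=(\Gamma,\theta)$ is regarded as a measure in the variables $(z,T)$, with weight $\|V\|=\theta\mathcal H^m\llcorner\Gamma$. It has $\Phi$-mean curvature $H$ if
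\begin{equation}\label{fv}
\int\langle B_\Phi(T),D\zeta(z)\rangle\,dV(z,T)=-\int(H,\zeta)\,d\|V\|
\end{equation}
for all compactly supported $C^1$ vector fields $\zeta$. We write $\|H\|_p$ for the norm in $L^p(\|V\|)$. Here $B_\Phi(T)=\Phi(T)T+T^\perp d\Phi(T)T$, with $d\Phi=D\Phi+D\Phi^t$, see \cite{DDG,DRT}. The kernel of $B_\Phi(T)$ is $T^\perp$, and $B_\Phi(T)^t/\Phi(T)$ is a projection onto $T$. With $\mathcal A(X)=\sqrt{\det(\id+X^tX)}$ and $F=F_\Phi:=\Phi(T_X)\mathcal A(X)$, one has
\begin{equation}\label{chart}
B_\Phi(T_X)=\frac1{\mathcal A(X)}\begin{pmatrix}F(X)\id-X^tDF(X)\\ DF(X)\end{pmatrix}\begin{pmatrix}\id& X^t\end{pmatrix}.
\end{equation}
We extend integrands to even, positively one-homogeneous functions of simple $m$-vectors.

\begin{Def}
The integrand $\Psi$ satisfies
\begin{itemize}
\item[(AC)] if, for every probability measure $\nu$ on $\G$, the kernel of $\int B_\Psi\,d\nu$ has dimension at most $n$ (this part is (AC1)), with equality only if $\nu$ is a Dirac mass;
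\item[(LH)] if $\frac{d^2}{dt^2}\big|_{t=0}\Psi((v_1+tw)\wedge v_2\wedge\dots\wedge v_m)>0$ whenever $v_1,\dots,v_m,w$ are linearly independent;
\item[(QEC)] if there is $c>0$ such that for every $P\in\G$ there is a matrix $\Lambda$ with $|\Lambda|=1$, $\Lambda P=0$ and $\langle B_\Psi(T),\Lambda\rangle\ge c|T-P|^2$ for all $T\in\G$.
\end{itemize}
\end{Def}

Equivalently, (LH) says that $D^2F_\Psi(X)[M,M]>0$ for all $X$ and all $M$ of rank one, in every orthonormal system of coordinates. (USAC) implies (QEC), and (QEC) implies (AC) \cite{JKL}. For $C^2$ integrands (QEC) also implies (LH) \cite[Proposition 2.1]{DFT}. Hence our $\Psi$ always satisfies (AC) and (LH).

\begin{Teo}[{\cite[Theorem 1.1]{DGPR}}]\label{t:MS}
Let $\mathcal K\subset\R^{N\times N}$ be a compact convex set of matrices of rank at least $m$. Let $\nu=\theta\mathcal H^m\llcorner M$ be a finite positive measure, with $M\subset\R^N$ Borel and $\mathcal H^m(M)<\infty$. If $A:M\to\mathcal K$ is Borel and $\dv(A\nu)$ is a finite measure, then
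\[
\nu(\R^N)\le C(\mathcal K)\,\mathcal H^m(M)^{1/m}\,|\dv(A\nu)|(\R^N).
\]
\end{Teo}

\begin{lemma}\label{l:density}
If $\eps$ is small enough, there is $c_0>0$ such that every $V$ as in Theorem \ref{A} satisfies $\|V\|(\BB_s(z))\ge c_0s^m$ whenever $z\in\spt\|V\|$ and $\BB_s(z)\subset\BB_1$.
\end{lemma}

\begin{proof}
By (AC1), we may take as $\mathcal K$ a small closed convex neighborhood of the convex hull of $B_\Psi(\G)$. It contains $B_\Phi(\G)$ if $\eps$ is small. Let $M(s)=\|V\|(\BB_s(z))$. Since $\theta\ge1$, Theorem \ref{t:MS} applied to $\|V\|\llcorner\BB_s(z)$ gives $M^{1-1/m}\le C(M'+\|H\|_pM^{1-1/p})$ for a.e. $s$. As $M\le2\omega_m$ and $p>m$, the last term can be absorbed. Thus $(M^{1/m})'\ge c$ a.e., and we integrate.
\end{proof}

\begin{lemma}\label{l:plane}
Let $\Phi_j\to\Psi$ in $C^1$. Let $V_j$ be rectifiable varifolds in $\BB_1$ with bounded masses and $\Phi_j$-mean curvature $H_j$. If $\|H_j\|_p+\int|P^\perp z|^2d\|V_j\|\to0$, then a subsequence converges as varifolds to $\theta_0\llbracket P\cap\BB_1\rrbracket$, for a constant $\theta_0\ge0$.
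\end{lemma}

\begin{proof}
A limit $V=\|V\|\otimes\nu_z$ is $\Psi$-stationary and $\|V\|$ is supported in $P$. Testing with $\psi(z)(w,z)e$, where $w\perp P$ and $e\in\R^N$, we find $P^\perp\subset\Ker\int B_\Psi\,d\nu_z$ for $\|V\|$-a.e. $z$. By (AC), $\nu_z=\delta_P$. Testing with $P$-valued fields then shows that $\|V\|$ has zero derivative along $P$.
\end{proof}

\subsection{Normalized integrands}\label{ss:norm}
We call $\Phi$ \emph{normalized} if $B_\Phi(S)=S$, that is, $F_\Phi(0)=1$ and $DF_\Phi(0)=0$.

For an invertible linear map $L$, let $\Phi^L(T):=\Phi(LT)J_TL$, where $LT$ is the image plane and $J_TL$ is the Jacobian of $L$ on $T$. Then
\[
B_{\Phi^L}(T)=(J_TL)\,L^tB_\Phi(LT)L^{-t}.
\]
So (E1) and (E2) are invariant under this operation. The image of $V$ under $L^{-1}$ has the same multiplicities as $V$, and its $\Phi^L$-mean curvature is $(J_TL)L^tH\circ L$.

If $L$ maps $S$ isometrically onto $P$ and maps $S^\perp$ onto $\Ker B_\Phi(P)^t$, then $\Phi^L/\Phi(P)$ is normalized. We refer to this change of coordinates as \emph{normalizing $\Phi$ at $P$}. If $\Phi_j\to\Psi$ in $C^2$ and $P_j\to P$, the maps $L_j$ can be chosen to converge, and the normalized integrands then converge in $C^2$. If $\Psi$ is normalized and $P=S$, we can take $L_j\to\id$.

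Suppose that $\Psi$ is normalized. Let $\bA:=D^2F_\Psi(0)$, a linear map of $\R^{n\times m}$, and set
\[
\cJ(s,X):=\begin{pmatrix}s\id& X^t\\ \bA X&0\end{pmatrix},\qquad q:=\begin{cases}1+\alpha&\text{under (E1)},\\ 3/2&\text{otherwise}.\end{cases}
\]
Note that $1<q<2<p$. By \eqref{chart}, as $X\to0$,
\begin{equation}\label{taylor}
B_\Psi(T_X)=S+\cJ(0,X)+o(|X|),\qquad\text{and under (E1) the remainder is }O(|X|^q).
\end{equation}
If $\Phi$ is also normalized and $\|\Phi-\Psi\|_{C^2}\le1$, then for all $T\in\G$
\begin{equation}\label{normest}
|SB_\Phi(T)S-S|\le C|T-S|^2,\qquad|B_\Phi(T)-B_\Psi(T)|\le C\|\Phi-\Psi\|_{C^2}|T-S|.
\end{equation}

\subsection{First order elliptic systems}
For a distribution $f$, let $f^*(x)$ be the supremum of $|f(\psi)|$ over all $r\in(0,\frac12]$ and all smooth $\psi$ with
\begin{equation}\label{bump}
\spt\psi\subset\overline{B_r(x)},\qquad|D^k\psi|\le r^{-m-k}\quad(k=0,1,2).
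\end{equation}
The function $f^*$ is lower semicontinuous. For a measure, it is bounded by a multiple of the Hardy--Littlewood maximal function.

A constant coefficient operator $\cP=\sum_{i=1}^m\cP_i\partial_i$ is \emph{elliptic} if $\sum_i\xi_i\cP_i$ is injective for every $\xi\in\R^m\setminus\{0\}$. Examples are the gradient and, by (LH), the operator $Y\mapsto(\dv\bA Y,\curl Y)$ on $\R^{n\times m}$-valued fields.

For elliptic $\cP$ let $\sK=(\cP^*\cP)^{-1}\cP^*$ and $\sT=\sK\dv$. These are Fourier multipliers, smooth away from the origin and homogeneous of degree $-1$ and $0$. Let $\nu,\lambda$ be finite measures with bounded support. If $\cP W=\dv\nu+\lambda$ in a ball $O$, then
\begin{equation}\label{rep}
W=\sT\nu+\sK\lambda+w,\qquad\cP^*\cP w=0\ \text{ in }O .
\end{equation}
Such a $w$ is smooth, and its derivatives on compact subsets of $O$ are bounded by its norm in the dual of $C^2_c(O)$. For these solutions, convergence as distributions implies locally smooth convergence.

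For $\psi$ as in \eqref{bump}, the standard kernel bounds give
\begin{equation}\label{kernel}
|D(\sT^t\psi)(x')|\le\frac C{(r+|x-x'|)^{m+1}},\qquad|\sK^t\psi(x')|\le\frac C{(r+|x-x'|)^{m-1}} .
\end{equation}
In particular, if $\nu$ has zero integral and is supported in a cube $Q$, then
\begin{equation}\label{tail}
\int_{\R^m\setminus RQ}(\sT\nu)^*\,dx\le\frac CR\|\nu\|\qquad\text{for }R\ge2 .
\end{equation}
We will use the following estimates, for $1<s<\infty$ and functions $f$ supported in $\overline O$:
\begin{equation}\label{CZ}
\begin{gathered}
\|(\sT f)^*\|_{L^s}\le C\|f\|_{L^s},\qquad|\{(\sT\nu)^*>t\}|\le\frac Ct\|\nu\|,\qquad\int\min\{(\sT\nu)^*,1\}^s\,dx\le C\|\nu\|,\\
\|(\sK\lambda)^*\|_{L^1(O)}\le C\|\lambda\|,\qquad\|\sK f\|_{C^{0,\gamma}(O)}\le C\|f\|_{L^p}.
\end{gathered}
\end{equation}
The first is the $L^s$ boundedness of $\sT$ and of the maximal function. The second follows from the first and \eqref{tail} by the Calder\'on--Zygmund decomposition, and the third follows from the second by integration in $t$. The fourth is a consequence of \eqref{kernel}, and the last is Morrey's inequality. See \cite{Stein} for this material.

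\begin{Def}
A sequence of vector measures $\nu_i$, supported in a fixed bounded set, is \emph{cancelling} if $\nu_i=\nu_i'+\sum_k\nu_{i,k}$, where $\nu_{i,k}$ is supported in a cube $Q_{i,k}$ and
\[
\sup_i\sum_k\|\nu_{i,k}\|<\infty,\qquad\|\nu_i'\|+\sum_k|Q_{i,k}|+\sum_k|\nu_{i,k}(\R^m)|\to0 .
\]
\end{Def}

The next lemma is a variant of the strong constancy lemma of \cite{All86}, compare also \cite{DPR}.

\begin{lemma}\label{l:cancel}
Let $\cP$ be elliptic. Let $W_i$ be measures on a ball $O$ that converge to $W$ as distributions and satisfy $\cP W_i=\dv\nu_i+\lambda_i$ in $O$. Assume that $\nu_i$ is cancelling and $\|\lambda_i\|\to0$. Then $W$ is a smooth function, and the densities of the absolutely continuous parts of $W_i$ converge to $W$ locally in measure.
\end{lemma}

\begin{proof}
Moving the average of $\nu_{i,k}$ over $Q_{i,k}$ into $\nu_i'$, we may assume that each $\nu_{i,k}$ has zero integral. The cubes shrink uniformly, and $\sT^t\psi$ is bounded and Lipschitz for every test function $\psi$. Hence $\sT\nu_i+\sK\lambda_i\to0$ as distributions, and the functions $w_i$ in \eqref{rep} converge locally smoothly to $W$. By \eqref{tail} and \eqref{CZ},
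\[
|\{(\sT\nu_i)^*>t\}|\le R^m\sum_k|Q_{i,k}|+\frac C{Rt}+\frac Ct\|\nu_i'\| .
\]
Letting $i\to\infty$ and then $R\to\infty$, we see that $(\sT\nu_i)^*\to0$ in measure. The same holds for $(\sK\lambda_i)^*$. Finally, the density of $W_i$ is the a.e. limit of $\varphi_r*W_i$ as $r\to0$, so it differs from $w_i$ by at most $C(\sT\nu_i)^*+C(\sK\lambda_i)^*$.
\end{proof}

\section{Flat sequences and Lipschitz approximation}\label{s:flat}

In this section and the next, $\Psi$ is normalized.

A pair $(\Phi,V)$ is \emph{admissible} in a cylinder, with constant $c_0>0$, if $V$ is a rectifiable varifold there with $\theta\ge1$, finite mass, bounded support and $\Phi$-mean curvature $H\in L^p$, and if $\|V\|(\BB_s(z))\ge c_0s^m$ for every ball contained in the cylinder and centered on $\spt\|V\|$. Along a sequence, $c_0$ is always fixed.

For a function $a$ on $\G$, let $[a]$ be the measure on $\R^m$ given by
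\[
[a](\psi):=\int\psi(x)a(T)\,dV(z,T).
\]
We set $\mu:=[1]$ and $\lambda:=\pi_\#(H\|V\|)$. For an $\R^{N\times N}$-valued measure $f$ on $\R^m$ we write $\dv f=\sum_{i\le m}\partial_ife_i$. Testing \eqref{fv} with fields independent of $y$ gives
\begin{equation}\label{projeq}
\dv[B_\Phi]=\lambda .
\end{equation}
By the area formula and $\theta\ge1$, for every Borel set $A\subset\R^N$,
\begin{equation}\label{gap}
\text{the absolutely continuous part of $\pi_\#(\|V\|\llcorner A)$ has density in $\{0\}\cup[1,\infty)$ a.e.}
\end{equation}

\begin{lemma}\label{l:sheet}
Let $(\Phi_j,V_j)$ be admissible in $C_1$, with $0\in\spt\|V_j\|$, $\limsup_j\mu_j(\varphi)<2$ and
\[
\|\Phi_j-\Psi\|_{C^2}+\int\varphi(x)|T-S|^2dV_j+\|H_j\|_p\to0 .
\]
Then, along a subsequence, $\mu_j\weak\theta_0\,dx$ in $B_1$ with $1\le\theta_0<2$. Moreover, for every $s<1$, the supremum of $|y|$ on $\spt\|V_j\|\cap C_s$ tends to zero.
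\end{lemma}

\begin{proof}
The masses are locally bounded. By \eqref{fv}, a limit of $\|V_j\|$ has zero derivative in the $x$ variables. So it has the form $dx\otimes\nu$, with $\nu(\R^n)<2$. By the lower density bound, every point of $\spt\nu$ is an atom of mass at least $c_0/\omega_m$, and the supports converge locally in the Hausdorff sense. Thus $\spt\nu$ is finite and contains $0$.

Each atom $y_0$ has mass at least $1$. Indeed, restrict $V_j$ to $\{|x|<\frac12,\ |y-y_0|<t\}$, with $t$ small. For large $j$ the restriction is supported in $\{|y-y_0|\le t/2\}$, so it satisfies \eqref{projeq}. Its projection $\mu_j'$ therefore solves $D\mu_j'=\dv\nu_j+\lambda_j'$ with $\|\nu_j\|+\|\lambda_j'\|\to0$. By Lemma \ref{l:cancel}, the density of $\mu_j'$ converges in measure to $\nu(\{y_0\})>0$, and we use \eqref{gap}.

It follows that $\nu=\theta_0\delta_0$ with $1\le\theta_0<2$. It remains to exclude points $(x_j,y_j)\in\spt\|V_j\|\cap C_s$ with $|y_j|\to\infty$. The same argument, applied to the translates of $V_j$ by $(0,-y_j)$, would produce a second sheet of multiplicity at least $1$. This would give $\limsup_j\mu_j(\varphi)\ge2$.
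\end{proof}

By scaling and contradiction, we obtain a quantitative version.

\begin{Cor}\label{c:sheet}
Given $\sigma,c_0>0$ there is $\eta>0$ with the following property. Let $(\Phi,V)$ be admissible in $C_r(x)$, let $(x,y)\in\spt\|V\|$, and assume
\[
\varphi_r*\mu(x)\le2-\sigma,\qquad\|\Phi-\Psi\|_{C^2}+\varphi_r*[|T-S|^2](x)+r^\gamma\|H\|_p\le\eta .
\]
Then $|y'-y|<r/2$ for all $(x',y')\in\spt\|V\|$ with $|x'-x|\le r/2$.
\end{Cor}

\begin{Def}\label{d:flat}
A sequence $(\Phi_j,V_j)$ of admissible pairs in $C_R$ is \emph{flat} if the $\Phi_j$ are normalized and converge to $\Psi$ in $C^2$, the masses are bounded, $\mu_j\weak\theta_0\,dx$ with $1\le\theta_0<2$, and
\[
\sup_{\spt\|V_j\|}|y|\to0,\qquad E_j:=\int_{C_R}|T-S|^q\,dV_j+\|H_j\|_p^q\to0 .
\]
An \emph{approximation} of the sequence on a ball $O\subset B_R$ consists of numbers $\theta_j\to\theta_0$, Borel sets $G_j\subset O$ and $1$-Lipschitz maps $u_j:O\to\R^n$ such that, for large $j$:
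\begin{itemize}
\item[(a)] over $O\setminus G_j$ the support of $\|V_j\|$ lies in the graph of $u_j$, and on $O\setminus G_j$ we have $\mu_j=\Theta_j\,dx$ with $\frac12\le\Theta_j\le2$;
\item[(b)] the measure $\kappa_j:=[|T-S|^q]+1_{G_j}(\mu_j+dx)+1_{O\setminus G_j}|\Theta_j-\theta_j|^q\,dx$ satisfies $\kappa_j(O)\le CE_j$.
\end{itemize}
\end{Def}

Constants may depend on the sequence, but not on $j$, and we often drop the index $j$. By (a), the tangent plane over a.e. $x\in O\setminus G$ is $T_{Du(x)}$. Hence $|Du|^qdx\le C\kappa$. By H\"older's inequality and $q<p$,
\begin{equation}\label{Hsplit}
\|1_G\lambda\|\le\|H\|_p\,\mu(G)^{1-1/p}=o(E_j),\qquad\|1_{O\setminus G}\lambda\|_{L^p}\le C\|H\|_p .
\end{equation}

The following is a version of Allard's Lipschitz approximation \cite{All86} for real multiplicities.

\begin{prop}\label{p:lip}
A flat sequence in $C_R$ has an approximation on $B_{3R/4}$. With $\cD_j:=\int_{C_R}|T-S|^2dV_j$, it can be chosen so that
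\begin{equation}\label{lipest}
|G_j|+\mu_j(G_j)\le C\cD_j,\qquad\int_{B_{3R/4}\setminus G_j}|\Theta_j-\theta_j|^s\,dx\le C(\cD_j+\|H_j\|_p^s)\quad\text{for }s\in\{q,2\}.
\end{equation}
\end{prop}

\begin{proof}
We may take $R=4$. Since $\cD_j\le CE_j$, property (b) follows from \eqref{lipest}.

By \eqref{normest}, the first $m$ rows of \eqref{projeq} read $D\mu=\dv\nu+\lambda'$, with $\|\nu\|\le C\cD_j$ and $|\lambda'|\le|\lambda|$. Write $\mu=\sT\nu+\sK\lambda'+w$ as in \eqref{rep}. The harmonic functions $w$ converge to $\theta_0$. From $Dw=\dv\nu+\lambda'-D(\sT\nu+\sK\lambda')$ we get $|Dw|\le C(\cD_j+\|H\|_p)$ on $B_{7/2}$. For a small $\eta'>0$ to be fixed, set
\[
\theta_j:=w(0),\qquad G:=\{x\in B_3:(\sT\nu)^*(x)+[|T-S|^2]^*(x)>\eta'\}.
\]
The set $G$ is open and $|G|\le C\cD_j/\eta'$.

Let $x\in B_3\setminus G$ and $M(r):=\sup_{t\ge r}t^{-m}\mu(B_t(x)\cap B_4)$, which is finite for $r>0$. For $t\ge r$ we have $t^{1-m}|\lambda|(B_t(x))\le t^\gamma\|H\|_pM(r)^{1-1/p}$. Summing over dyadic radii in \eqref{kernel}, we obtain for $r\le\frac12$
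\begin{equation}\label{dens}
|\varphi_r*\mu(x)-\theta_j|\le C(\sT\nu)^*(x)+C\cD_j+C\|H\|_p\big(1+M(r)^{1-1/p}\big).
\end{equation}
Since $\mu(B_t(x))\le Ct^m\varphi_{2t}*\mu(x)$, this gives $M(r)\le C+CM(r)^{1-1/p}$. Hence $M(r)\le C$ for all $r$. In particular $\mu$ is absolutely continuous on $B_3\setminus G$.

Fix $\sigma>0$ with $\theta_0<2-\sigma$. If $\eta'$ is small and $j$ is large, \eqref{dens} yields $\frac12\le\varphi_r*\mu(x)\le2-\sigma$. Letting $r\to0$ and using the third estimate in \eqref{CZ}, we get the bounds on $\Theta_j$ in (a) and in \eqref{lipest}.

For $x\in G$ let $r(x)=\dist(x,B_3\setminus G)$. The bound on $M$ at a nearby point of $B_3\setminus G$ gives $\mu(B_{5r(x)}(x))\le Cr(x)^m\le C|B_{r(x)}(x)\cap G|$. By Vitali's covering theorem, $\mu(G)\le C|G|$.

Finally, let $(x,y),(x',y')\in\spt\|V\|$ with $x\in B_3\setminus G$. If $|y-y'|>|x-x'|$, we contradict Corollary \ref{c:sheet} with $r=2|y-y'|$, provided $\eta'$ is small and $j$ is large. So the support over $B_3\setminus G$ is the graph of a $1$-Lipschitz map, which we extend by Kirszbraun's theorem.
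\end{proof}

Given an approximation, we split the stress into a linear part and a remainder. On $O$ we define
\begin{equation}\label{fields}
\vartheta:=\mu-\theta_j\,dx,\qquad Y:=\theta_jDu\,dx,\qquad f:=[B_\Psi]-\theta_jS\,dx,\qquad g:=f-\cJ(\vartheta,Y).
\end{equation}
So far we have used only variations that do not depend on $y$. Those that are linear in $y$ control the last $n$ columns of the remainder.

\begin{lemma}\label{l:vertical}
For every approximation of a flat sequence and every $\psi\in C_c^\infty(O)$, we have $g_j(\psi)S^\perp=o(E_j)$.
\end{lemma}

\begin{proof}
The maps $u_j$ tend to zero uniformly, because they are $1$-Lipschitz, uniformly small outside $G_j$, and $|G_j|\to0$. After a small vertical translation we may therefore assume that $u$ has zero mean. Let $q'>q$ be the conjugate exponent of $q$. By Poincar\'e's inequality,
\begin{equation}\label{qprime}
\|u\|_{L^{q'}}^{q'}\le\|u\|_{L^\infty}^{q'-q}\|u\|_{L^q}^q=o(E_j).
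\end{equation}
Fix $k\le n$, and identify $\R^m$ with $S$. Testing \eqref{fv} with $\psi(x)y^ke$, for $e\in\R^N$, gives
\[
[B_\Phi](\psi)e_{m+k}=-\int y^k\big(B_\Phi(T)D\psi+\psi H\big)\,dV .
\]
On the left we may replace $\Phi$ by $\Psi$ with an error $o(E_j)$. Indeed $(B_\Phi-B_\Psi)(T)=(B_\Phi-B_\Psi)(T)T$ and $|Te_{m+k}|\le|T-S|$, so \eqref{normest} bounds the error by $o(1)\int|T-S|^2dV$.

We compare the right side with $-\theta_j\int u^kD\psi\,dx=\cJ(\vartheta,Y)(\psi)e_{m+k}$. The parts of both integrals over $G$ are $o(E_j)$, by (b), \eqref{Hsplit} and the smallness of the heights. Over $O\setminus G$ their difference is at most
\[
C\int_{O\setminus G}|u|\big(|\Theta-\theta_j|+|Du|+|H(x,u(x))|\big)\,dx\le C\|u\|_{L^{q'}}E_j^{1/q},
\]
which is $o(E_j)$ by \eqref{qprime}.
\end{proof}

\section{The atomic condition and concentration of the tilt}\label{s:conc}

This section is the core of the paper. We prove the following:

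\begin{Teo}\label{t:noconc}
Every flat sequence in $C_R$ satisfies
\[
\int_{C_{R/4}}|T-S|^2\,dV_j=o(E_j).
\]
\end{Teo}

We take $R=4$. A flat sequence in $C_4$ is \emph{concentrating} if $E_j>0$ and $\liminf_jE_j^{-1}\int_{C_1}|T-S|^2dV_j>0$. Since $q<2$, in this case there are $t_0,c_1>0$ such that, for large $j$,
\begin{equation}\label{beta}
\beta_j:=[1_{\{|T-S|\ge t_0\}}]\qquad\text{satisfies}\qquad\beta_j(B_1)\ge c_1E_j .
\end{equation}
Let $Z\subset\G$ be a closed set containing $S$. We say that the sequence is \emph{carried by} $Z$ if $V_j(C_4\times K)=o(E_j)$ for every compact $K\subset\G\setminus Z$. By \eqref{beta}, $\{S\}$ carries no concentrating sequence.

\begin{prop}\label{p:reduce}
Assume (E1). If $Z$ carries a concentrating sequence, then some concentrating sequence is carried by a set $Z'\subset Z$ with $\dim\spn B_\Psi(Z')<\dim\spn B_\Psi(Z)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:noconc}]
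Assume (E1). If the theorem fails, a subsequence is concentrating, and it is carried by $\G$. Proposition \ref{p:reduce} can then be applied indefinitely, which is absurd.

Assume (E2), and let $\Lambda=\Lambda S^\perp$ be given by (QEC) at $S$. The function $\langle B_\Psi(\cdot),\Lambda\rangle$ attains its minimum, zero, at $S$. By \eqref{taylor}, $\Lambda$ is orthogonal to the image of $\cJ$. Hence $c[|T-S|^2]\le\langle f,\Lambda\rangle=\langle gS^\perp,\Lambda\rangle$ on $B_3$, and Lemma \ref{l:vertical} concludes.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:reduce}]
Take an approximation on $B_3$ and recall \eqref{fields}. On $G$ we have $|g|\le C(\mu+dx)$. Outside $G$, by \eqref{taylor}, $g$ has density $(\Theta-\theta_j)\cJ(0,Du)+O(|Du|^q)$. Since $\Theta$ and $Du$ are bounded and $q<2$, we conclude that
\begin{equation}\label{gbound}
|g|\le C\kappa .
\end{equation}

Let $\mathcal N$ be the convex cone of linear functionals $\ell$ on $\R^{N\times N}$ such that
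\[
\ell(S)=0,\qquad\ell(B_\Psi(T))\ge0\quad\text{for all }T\in Z .
\]
Fix $\ell_1,\dots,\ell_k\in\mathcal N$ spanning the same linear space as $\mathcal N$, and set $\chi:=[\dist(\cdot,Z)]$. Since $B_\Psi$ is Lipschitz, every $\ell\in\mathcal N$ satisfies
\begin{equation}\label{almostpos}
\ell(f)=[\ell\circ B_\Psi],\qquad|\ell(f)|\le[|\ell\circ B_\Psi|]\le\ell(f)+C_\ell\,\chi .
\end{equation}
We will study the direction of the vector measure $\Xi$ with respect to the positive measure $\rho$, where
\[
\Xi:=\big(g,\ell_1(f),\dots,\ell_k(f)\big)\llcorner B_{3/2},\qquad\rho:=|\Xi|+\kappa\llcorner B_{3/2}.
\]
The total mass of $\rho$ need not be $O(E_j)$. This is why we first pass to suitable level sets.

\medskip
\noindent\fbox{Step 1: level sets.}
\smallskip

For $\delta\in(0,1)$ consider the open set
\[
U_\delta:=\{x\in B_2:\vartheta^*(x)+Y^*(x)+\kappa^*(x)+\chi^*(x)^{1/2}>\delta\}.
\]
We claim that there is a constant $C$, \emph{independent of $\delta$}, such that
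\begin{equation}\label{weak}
|U_\delta|\le CE_j/\delta\qquad\text{for all }j\ge j(\delta).
\end{equation}
For $\kappa^*$ this is the weak type estimate for the maximal function. Next, for every $t>0$,
\[
\chi\le2t\,dx+t1_G\mu+C[1_{\{\dist(\cdot,Z)\ge t\}}]\qquad\text{on }B_3 .
\]
The last two measures have mass at most $CtE_j+o(E_j)$, since the sequence is carried by $Z$. As $t$ is arbitrary, $|\{\chi^*>s\}\cap B_2|=o(E_j)$ for every $s>0$.

Finally, with $b:=[B_\Phi-B_\Psi]$, equation \eqref{projeq} gives the elliptic system
\begin{equation}\label{system}
(D\vartheta,\dv\bA Y)=\dv\cJ(\vartheta,Y)=-\dv(g+b)+\lambda,\qquad\curl Y=0
\end{equation}
in $B_3$. We apply \eqref{rep} and \eqref{CZ}. By \eqref{gbound}, the term containing $g$ contributes at most $CE_j/\delta$ to \eqref{weak}. By \eqref{normest} and \eqref{Hsplit},
\[
\|1_Gb\|+\|1_{B_3\setminus G}b\|_{L^q}^q+\|1_G\lambda\|=o(E_j),
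\]
so these terms contribute $o(E_j)$ for fixed $\delta$. The term $\sK(1_{B_3\setminus G}\lambda)$ tends to zero uniformly. So does $w$ on $B_{5/2}$, because $(\vartheta,Y)\to0$ as distributions. This proves \eqref{weak}.

Let $\mathcal W_\delta$ be a Whitney decomposition of $U_\delta$, see \cite[Chapter VI]{Stein}. For $Q\in\mathcal W_\delta$ let $r_Q$ be its side and $Q^*=\frac98Q$. On $Q^*$ the distance from $\R^m\setminus U_\delta$ is comparable to $r_Q$. Let $\phi_Q\in C_c^\infty(Q^*)$ be the associated nonnegative partition of unity, so that $\sum_Q\phi_Q=1_{U_\delta}$ and $|D^h\phi_Q|\le C_hr_Q^{-h}$.

By \eqref{weak}, the cubes shrink uniformly as $j\to\infty$. Fix $R\ge2$. For large $j$, if $RQ$ meets $B_{3/2}$, there is a point of $B_2\setminus U_\delta$ within distance $Cr_Q$ of $Q$. At that point $f^*\le C\delta$, by \eqref{gbound}. Testing \eqref{almostpos} with a nonnegative bump function, we obtain for such cubes
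\begin{equation}\label{cube}
\rho(RQ)\le C_R\,\delta|Q|,\qquad\chi(Q^*)\le C\delta^2|Q|,\qquad|\vartheta(\psi)|+|Y(\psi)|\le C\delta|Q|,
\end{equation}
where $\psi\in C_c^\infty(Q^*)$ is arbitrary with $|D^h\psi|\le r_Q^{-h}$ for $h\le2$. For the other cubes the first inequality is trivial. In particular, for $j\ge j(\delta)$,
\begin{equation}\label{rhoU}
\rho(U_\delta)\le C\delta|U_\delta|\le CE_j .
\end{equation}
Since $\beta\le C\kappa$, we also have $\beta\le C\delta\,dx$ on $B_2\setminus U_\delta$. By \eqref{gap},
\begin{equation}\label{betaU}
\beta(B_2\setminus U_\delta)=0\qquad\text{if $\delta$ is small enough.}
\end{equation}

\medskip
\noindent\fbox{Step 2: a cube on which $\Xi$ has almost constant direction.}
\smallskip

Define
\[
\sa_Q:=\frac{\Xi(\phi_Q)}{\rho(\phi_Q)},\qquad I(\delta):=\sum_{Q\in\mathcal W_\delta}\rho(\phi_Q)|\sa_Q|^2,
\]
with $\sa_Q=0$ if the denominator vanishes. Then $|\sa_Q|\le1$ and $I(\delta)\le\rho(U_\delta)$.

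Let $\delta<\delta'$, so that $U_{\delta'}\subset U_\delta$. Below, $Q$ ranges in $\mathcal W_\delta$ and $Q'$ in $\mathcal W_{\delta'}$, and $Q\sim Q'$ means that $Q^*$ meets $Q'^*$. If $Q\sim Q'$, then $r_{Q'}\le Cr_Q$. The distance from $\R^m\setminus U_\delta$ varies by a bounded factor on $Q'^*$, so each $Q'$ is related to a bounded number of cubes $Q$. Set
\[
\operatorname{Err}(Q):=\sum_{Q'}\rho(\phi_Q\phi_{Q'})|\sa_{Q'}-\sa_Q|^2+\int_{U_\delta\setminus U_{\delta'}}\phi_Q\,d\rho+\delta\sum_{Q'\sim Q}|Q'| .
\]
We claim that, for large $j$,
\begin{equation}\label{variance}
\sum_Q\operatorname{Err}(Q)\le I(\delta')-I(\delta)+3\rho(U_\delta\setminus U_{\delta'})+C(\delta/\delta')^{\frac1{m+1}}E_j .
\end{equation}
The second terms of $\operatorname{Err}$ add up to $\rho(U_\delta\setminus U_{\delta'})$. The third terms add up to at most $C(\delta/\delta')E_j$, by \eqref{weak}. For the first terms let $\sa:=\sum_Q\phi_Q\sa_Q$, so that $|\sa|\le1$ and $\int\sa\cdot d\Xi=I(\delta)$. Expanding the squares, their sum is at most
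\[
I(\delta')+I(\delta)-2\sum_{Q'}\int\phi_{Q'}\,\sa\cdot\sa_{Q'}\,d\rho .
\]
The measure $\phi_{Q'}(\Xi-\sa_{Q'}\rho)$ has zero integral and mass at most $2\rho(\phi_{Q'})$. Therefore
\[
\Big|\sum_{Q'}\int\phi_{Q'}\,\sa\cdot\sa_{Q'}\,d\rho-I(\delta)\Big|\le\rho(U_\delta\setminus U_{\delta'})+2\sum_{Q'}\rho(\phi_{Q'})\osc_{Q'^*}\sa .
\]
Let $t\in(0,1)$. If $r_{Q'}\le tr_Q$ for all $Q\sim Q'$, then $\osc_{Q'^*}\sa\le Ct$. Otherwise $Q'^*$ lies in a fixed dilate of some $Q$ with $r_Q<r_{Q'}/t$, and \eqref{cube} gives $\rho(\phi_{Q'})\le C\delta t^{-m}|Q'|$. By \eqref{rhoU} and \eqref{weak}, the last sum is at most $C(t+t^{-m}\delta/\delta')E_j$. The choice $t=(\delta/\delta')^{1/(m+1)}$ proves \eqref{variance}.

Pass to a subsequence such that $I(\delta)/E_j$ and $\rho(U_\delta)/E_j$ converge as $j\to\infty$ for every rational $\delta\in(0,1)$. By \eqref{rhoU}, the limits are bounded independently of $\delta$. Choose rational $\delta_i\downarrow0$, with $\delta_i/\delta_{i-1}\to0$, along which both limits converge. We apply \eqref{variance} with $\delta=\delta_i$, $\delta'=\delta_{i-1}$ and $j=j_i$. If $j_i\to\infty$ fast enough, then
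\begin{equation}\label{ji}
\sum_Q\operatorname{Err}(Q)=o(E_{j_i}),\qquad\|\Phi_{j_i}-\Psi\|_{C^2}+\|H_{j_i}\|_p\le\delta_i^2 .
\end{equation}
By \eqref{weak}, \eqref{beta} and \eqref{betaU}, there are $c>0$ and $M_i\to\infty$ such that, for large $i$,
\[
\sum_Q\big(c\,\delta_i|Q|+M_i\operatorname{Err}(Q)\big)<c_1E_{j_i}\le\sum_Q\int_{B_1}\phi_Q\,d\beta .
\]
At least one cube $Q_i$ satisfies the corresponding inequality for a single term. Then $Q_i^*$ meets $B_1$, and we may assume $Q_i^*\subset B_{3/2}$. As $\beta(\phi_{Q_i})\le C\delta_i|Q_i|$ by \eqref{cube}, we get
\begin{equation}\label{goodcube}
\beta(\phi_{Q_i})\ge c\,\delta_i|Q_i|,\qquad\operatorname{Err}(Q_i)=o(\delta_i|Q_i|).
\end{equation}

\medskip
\noindent\fbox{Step 3: a new concentrating sequence.}
\smallskip

We now apply homotheties of $\R^N$ to the varifolds, and transform $u$, $G$ and the cubes accordingly. Measures on $\R^m$ are pushed forward and multiplied by the factor that preserves $dx$. The definitions of $\kappa,\vartheta,Y,f,g,\chi,\beta$ are compatible with this operation. We keep the same symbols for the transformed objects, now indexed by $i$.

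First map $Q_i$ to the unit cube. Along a subsequence, $\phi_{Q_i}\to\phi$ uniformly, the measures $\delta_i^{-1}\beta\llcorner Q_i^*$ converge to some $\beta_\infty$, and
\[
\sa_{Q_i}\to\bar\sa=(\bar g,\bar l_1,\dots,\bar l_k).
\]
By \eqref{goodcube}, $\beta_\infty(\phi)>0$. Choose a ball centered on $\spt\beta_\infty$ whose sixfold dilate is compactly contained in $\{\phi>0\}$. By a further fixed homothety, assume that this ball is $B_1$. Then $\phi_{Q_i}\ge c>0$ on $B_6$. From \eqref{cube} and \eqref{ji},
\begin{equation}\label{new}
\kappa(B_6)\le\rho(B_6)\le C\delta_i,\qquad\beta(B_1)\ge c\,\delta_i,\qquad\chi(B_6)+\|H\|_p+\|\Phi-\Psi\|_{C^2}\le C\delta_i^2 ,
\end{equation}
and $(\vartheta,Y)/\delta_i$ is bounded in the dual of $C_c^2(B_6)$. In particular $\mu(B_6)\le C$ and $\mu\weak\theta_0\,dx$.

Translate vertically so that $u$ has zero mean on $B_6$. Since $u$ is $1$-Lipschitz and $\int_{B_6}|Du|^q\to0$, it tends to zero uniformly. Let $s\in(0,1)$ and $i$ be large. If a point $z\in\spt\|V\|\cap C_5$ had $|y|\ge2s$, all the mass in $\BB_s(z)$ would lie over $G$. This would give $c_0s^m\le\kappa(B_6)\to0$. So the heights tend to zero in $C_5$.

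Thus the new sequence is flat in $C_5$ and in $C_4$, and in both cases $E_i$ is comparable to $\delta_i$. In $C_4$ it is concentrating. The transformed $G$ and $u$, with the numbers $\theta_{j_i}$, form an approximation of it on $B_5$.

We next record what the second part of \eqref{goodcube} says. The cubes $Q'\in\mathcal W_{\delta_{i-1}}$ such that $Q'^*$ meets $B_5$ have total volume tending to zero. In particular $Q'^*\subset B_6$ for large $i$. Summing over these cubes and using the Cauchy--Schwarz inequality,
\[
\sum_{Q'}\big|(\Xi-\bar\sa\rho)(\phi_{Q'})\big|=\sum_{Q'}\rho(\phi_{Q'})|\sa_{Q'}-\bar\sa|=o(\delta_i),\qquad\rho(B_5\setminus U_{\delta_{i-1}})=o(\delta_i).
\]
Consequently:
\begin{itemize}
\item[(i)] $(\Xi-\bar\sa\rho)/\delta_i$ agrees on $B_5$ with a cancelling sequence;
\item[(ii)] the density of the absolutely continuous part of $\rho/\delta_i$ tends to zero in measure on $B_5$.
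\end{itemize}
Along a subsequence, $W_i:=(\rho,\vartheta,Y)/\delta_i$ converges as distributions in $B_5$. The limit $\rho_\infty$ of its first component is a nonzero measure, by \eqref{new} and $\beta\le C\rho$. By (i),
\begin{equation}\label{limits}
g/\delta_i\weak\bar g\,\rho_\infty,\qquad\ell_h(f)/\delta_i\weak\bar l_h\,\rho_\infty\quad(1\le h\le k).
\end{equation}
Lemma \ref{l:vertical}, applied to the new sequence, now gives
\begin{equation}\label{gperp}
\bar gS^\perp=0 .
\end{equation}

\medskip
\noindent\fbox{Step 4: the layer.}
\smallskip

For $(r,s,X)\in\R\times\R\times\R^{n\times m}$ let $\mathcal F(r,s,X):=r\bar g+\cJ(s,X)$, so that $f=\mathcal F(\rho,\vartheta,Y)+(g-\bar g\rho)$. Consider the first order operator
\[
\cP(r,s,X):=\Big(\dv\mathcal F(r,s,X),\ \curl X,\ \big(D(\ell_h(\mathcal F(r,s,X))-\bar l_hr)\big)_{h\le k}\Big).
\]
By \eqref{system}, in $B_5$ we have $\curl Y=0$ and
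\[
\dv\mathcal F(\rho,\vartheta,Y)=-\dv(g-\bar g\rho+b)+\lambda,\qquad
\ell_h(\mathcal F(\rho,\vartheta,Y))-\bar l_h\rho=(\ell_h(f)-\bar l_h\rho)-\ell_h(g-\bar g\rho).
\]
Here $b$ and $\lambda$ refer to the new sequence, and have mass $O(\delta_i^2)$ in $B_5$ by \eqref{new}. By (i), $\cP W_i=\dv\nu_i+\lambda_i$ with $\nu_i$ cancelling and $\|\lambda_i\|\to0$. If $\cP$ were elliptic, Lemma \ref{l:cancel} and (ii) would give $\rho_\infty=0$. So $\cP$ is not elliptic.

Hence there are $\xi\in\R^m\setminus\{0\}$ and $(r,s,X)\ne0$ such that $X=v\otimes\xi$ for some $v\in\R^n$, and $\hat f:=\mathcal F(r,s,X)$ satisfies
\[
\hat f\begin{pmatrix}\xi\\0\end{pmatrix}=0,\qquad\ell_h(\hat f)=r\,\bar l_h\quad(1\le h\le k).
\]
If $r=0$, the first equation reads $s\xi=0$ and $\bA(v\otimes\xi)\xi=0$. Then $s=0$, and $v=0$ by (LH), a contradiction. We may therefore assume $r=1$. By \eqref{limits} and linearity,
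\begin{equation}\label{elllimit}
\ell(f)/\delta_i\weak\ell(\hat f)\,\rho_\infty\quad\text{in }B_5,\qquad\text{for every }\ell\in\mathcal N .
\end{equation}
By \eqref{gperp}, $\hat f$ maps $(0,y)$ to $((v,y)\xi,0)$ for every $y\in\R^n$. It follows that, for every $t\in\R$,
\begin{equation}\label{rank}
(S+t\hat f)\begin{pmatrix}-t(v,y)\xi\\ y\end{pmatrix}=0\quad\text{for all }y\in\R^n,\qquad\text{and so}\qquad\dim\Ker(S+t\hat f)\ge n .
\end{equation}
It is essential that \eqref{rank} holds exactly, and not only to first order in $t$.

\medskip
\noindent\fbox{Step 5: the atomic condition.}
\smallskip

Let $\mathcal L:=\spn B_\Psi(Z)$. Let $\mathcal C\subset\mathcal L$ be the convex cone of finite sums
\[
a_0S+\sum_{h\ge1}a_hB_\Psi(T_h),\qquad a_0\in\R,\quad a_h\ge0,\quad T_h\in Z .
\]
It spans $\mathcal L$, and $\mathcal N$ is the set of functionals that are nonnegative on it. By \eqref{almostpos}, \eqref{new} and \eqref{elllimit}, $\ell(\hat f)\ge0$ for all $\ell\in\mathcal N$. This applies to $\pm\ell$ when $\ell$ vanishes on $\mathcal L$. Hence $\hat f\in\mathcal L$.

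We claim that $\hat f$ is not an interior point of $\mathcal C$ relative to $\mathcal L$. Otherwise pick $T_0\in Z\setminus\{S\}$. For small $a>0$ we have $\hat f-aB_\Psi(T_0)\in\mathcal C$. For $M>0$ large,
\[
MS+\hat f=(M+a_0)B_\Psi(S)+aB_\Psi(T_0)+\sum_{h\ge1}a_hB_\Psi(T_h)
\]
is then the integral of $B_\Psi$ against a positive finite measure that charges both $S$ and $T_0$. By \eqref{rank} its kernel has dimension at least $n$. This contradicts (AC).

By the separation theorem, there is $\ell\in\mathcal N$, not identically zero on $\mathcal L$, with $\ell(\hat f)\le0$. So $\ell(\hat f)=0$. Using \eqref{elllimit}, \eqref{almostpos} and \eqref{new} once more,
\[
\int_{C_4}\big(|\ell(B_\Psi(T))|+\dist(T,Z)\big)\,dV_i=o(\delta_i)=o(E_i).
\]
The integrand is continuous, and it is positive outside $Z':=\{T\in Z:\ell(B_\Psi(T))=0\}$. Therefore the concentrating sequence of Step 3 is carried by $Z'$. Finally, $\spn B_\Psi(Z')\subset\mathcal L\cap\Ker\ell$ is a proper subspace of $\mathcal L$.
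\end{proof}

\section{Regularity}\label{s:reg}

We first deduce from Theorem \ref{t:noconc} the decay of the tilt excess in $L^q$. For an admissible pair, set
\[
\se(x,r,P):=\Big(r^{-m}\int_{C_r(x)}|T-P|^q\,dV\Big)^{1/q},\qquad\sh(r):=r^\gamma\|H\|_p .
\]

\begin{prop}[Excess decay]\label{p:decay}
Let $\Psi$ be normalized and let $\sigma,c_0>0$. There are $\tau\in(0,1)$ and $\eps,C>0$ with the following property. Let $(\Phi,V)$ be admissible in a cylinder containing $\overline{C_r(x)}$, and let $x\in\pi(\spt\|V\|)$. Write $\se=\se(x,r,P)$ and $\sh=\sh(r)$, and assume
\[
\varphi_r*\mu(x)\le2-\sigma,\qquad\|\Phi-\Psi\|_{C^2}+|P-S|+\se+\sh\le\eps .
\]
Then there is $P'\in\G$ such that
\[
\se(x,\tau r,P')\le\tfrac12\tau^\gamma\se+C\sh,\qquad|P'-P|+|\varphi_{\tau r}*\mu(x)-\varphi_r*\mu(x)|\le C(\se+\sh).
\]
\end{prop}

\begin{proof}
We may assume $r=1$, $x=0$ and $0\in\spt\|V\|$.

The estimate on $\mu$ holds for any $\tau$. Let $\zeta$ be the smooth radial field with $\dv\zeta=\varphi-\varphi_\tau$. It is supported in $\overline{B_1}$, and $|\zeta|+|D\zeta|\le C_\tau\varphi$ because $\varphi$ is radially nonincreasing. The upper left $m\times m$ block $A$ of $B_\Phi(P)$ is close to the identity. Testing \eqref{fv} with $(A^{-t}\zeta(x),0)$ gives
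\[
|\mu(\varphi-\varphi_\tau)|\le C_\tau\int\varphi(x)\big(|T-P|+|H|\big)\,dV\le C_\tau(\se+\sh).
\]

For the rest we prove the following claim, with a constant $C_1=C_1(\Psi,p)$. Let $\tau<\frac1{100}$, and consider a sequence satisfying the assumptions with $\eps_j\to0$. Then along a subsequence there are planes $P_j'$ with
\begin{equation}\label{claim}
\se(0,\tau,P_j')\le C_1(\tau\se_j+\sh_j),\qquad|P_j'-P_j|\le C_1(\se_j+\sh_j).
\end{equation}
The proposition follows by contradiction, once $\tau$ is chosen with $C_1\tau\le\frac12\tau^\gamma$.

Apply Lemma \ref{l:sheet}, and then normalize $\Phi_j$ at $P_j$ by maps $L_j\to\id$. We obtain a flat sequence in $C_{1/2}$ with $E_j\le C(\se_j+\sh_j)^q$. By Theorem \ref{t:noconc}, $\cD_j:=\int_{C_{1/8}}|T-S|^2dV_j=o(E_j)$. Apply Proposition \ref{p:lip} in $C_{1/8}$, and let $O=B_{3/32}$. Since $\|H\|_p^2=o(E_j)$, we get
\begin{equation}\label{small}
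|G|+\mu(G)+\int_{O\setminus G}|\Theta-\theta_j|^2dx+\int_O|Du|^2dx=o(E_j),\qquad\int_O|Du|^qdx\le CE_j .
\end{equation}
In this proof, the constants written as $C$ do not depend on $\tau$ or on the sequence, provided $j$ is large.

Let $B'(X)$ be the lower left block of $B_\Phi(T_X)$, and $Y=\theta_jDu$. The last $n$ rows of \eqref{projeq} take the form
\[
\dv\bA Y=\dv(\nu+k)+\lambda',\qquad k:=\theta_j\big(\bA Du-B'(Du)\big)1_{O\setminus G},\qquad|\lambda'|\le|\lambda| .
\]
The measure $\nu$ collects the terms on $G$ and the term $-(\Theta-\theta_j)B'(Du)$ outside $G$. By \eqref{small}, $\|\nu\|=o(E_j)$. By \eqref{taylor} and \eqref{normest}, for every $t>0$ and large $j$ we have $|k|^q\le t|Du|^q+C_t|Du|^2$. Hence $\|k\|_{L^q}^q=o(E_j)$.

Since $\curl Y=0$, formula \eqref{rep} gives $Y=Y_1+Y_2$, where
\[
Y_1=w+\sK(1_{O\setminus G}\lambda'),\qquad Y_2=\sT(\nu+k)+\sK(1_G\lambda').
\]
The norm of $w$ in the dual of $C^2_c(O)$ is at most $CE_j^{1/q}$. By the interior estimates, \eqref{CZ} and \eqref{Hsplit},
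\[
|Y_1(x)|\le CE_j^{1/q},\qquad|Y_1(x)-Y_1(0)|\le C|x|E_j^{1/q}+C\|H\|_p\qquad\text{on }B_{1/16}.
\]
In particular $Y_2=Y-Y_1$ is a uniformly bounded function on $B_{1/16}$, so that $|Y_2|\le C\min\{Y_2^*,1\}$ a.e. there. By \eqref{CZ} and \eqref{Hsplit},
\[
\int_{B_{1/16}}|Y_2|^q\,dx\le C\big(\|\nu\|+\|k\|_{L^q}^q+\|1_G\lambda\|\big)=o(E_j).
\]
With $X_j:=Y_1(0)/\theta_j$, we conclude that $|X_j|\le CE_j^{1/q}$ and
\[
\int_{C_{2\tau}}|T-T_{X_j}|^q\,dV\le C\int_{B_{2\tau}}|Du-X_j|^q\,dx+C\mu(G)\le C\tau^m\big(\tau^qE_j+\|H\|_p^q\big)+o(E_j).
\]
For large $j$, the map $L_j^{-1}$ sends the part of the original support in $C_\tau$ into $C_{2\tau}$. So \eqref{claim} holds with $P_j'=L_jT_{X_j}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Suppose that $\Phi_j,V_j,P_j$ satisfy the assumptions with $\eps=1/j$, and that the conclusion fails with $C=j$. We may assume $P_j\to P$. By Lemmas \ref{l:density} and \ref{l:plane}, a subsequence converges to $\theta_0\llbracket P\cap\BB_1\rrbracket$ with $0<\theta_0\le2-\sigma$, and the supports converge locally in the Hausdorff sense.

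Normalize $\Phi_j$ at $P_j$, and keep the same notation. Now $P_j=S$ and $\Psi$ is normalized. Restricting to a thin neighborhood of $B_{7/8}\times\{0\}$, we obtain admissible pairs in $C_{7/8}$ with
\[
\sup_{\spt\|V_j\|}|y|\to0,\qquad\mu_j\weak\theta_0\,dx,\qquad\int|T-S|^q\,dV_j\to0 .
\]
Let $K_j:=\pi(\spt\|V_j\|)\cap B_{3/4}$. We use Proposition \ref{p:decay} with $\sigma/4$ in place of $\sigma$.

Let $x\in K_j$ and $s\le\frac1{16}$. Suppose that $\varphi_s*\mu_j(x)\le2-\sigma/2$ and that $d:=\se(x,s,S)+\sh(s)$ is small enough. Then the proposition can be iterated, starting from $P^0=S$. Indeed, by induction it gives planes $P^k$ with
\begin{equation}\label{iterate}
\se(x,\tau^ks,P^k)\le C\tau^{k\gamma}d,\qquad|P^k-S|+|\varphi_{\tau^ks}*\mu_j(x)-\varphi_s*\mu_j(x)|\le Cd ,
\end{equation}
and these bounds preserve its assumptions.

For large $j$ we may start from any $x\in K_j$ and $s\in[\frac\tau{16},\frac1{16}]$, with $d\to0$ uniformly. It follows that, uniformly in $x\in K_j$ and $0<s\le\frac1{16}$,
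\begin{equation}\label{allscales}
\varphi_s*\mu_j(x)\to\theta_0,\qquad\mu_j(B_s(x))\le Cs^m,\qquad\se(x,s,S)\to0 .
\end{equation}
In particular \eqref{iterate} holds for all such $x$ and $s$.

As in Proposition \ref{p:lip}, Corollary \ref{c:sheet} and \eqref{allscales} show that the support over $K_j$ is the graph of a $1$-Lipschitz map $u_j$. Moreover $B_{2/3}\subset K_j$ for large $j$. Otherwise take $x_j'\in B_{2/3}\setminus K_j$ and a nearest point $x_j\in K_j$. Their distance $d_j$ tends to zero, by the Hausdorff convergence. Rescale $V_j$ around $(x_j,u_j(x_j))$ by the factor $1/(2d_j)$. By \eqref{allscales}, Lemma \ref{l:sheet} applies. But the rescaled projections vanish on a ball of radius $\frac12$ contained in $B_1$, a contradiction.

By the lower density bound, the multiplicity is positive, hence at least $1$, at $\mathcal H^m$-a.e. point of the graph. So $\mu_j\ge dx$ on $B_{2/3}$. Now \eqref{iterate}, \eqref{allscales} and Campanato's criterion give $u_j\in C^{1,\gamma}_{\rm loc}(B_{2/3})$ and
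\[
s^\gamma[Du_j]_{C^{0,\gamma}(B_{s/4}(x))}\le C\big(\|Du_j\|_{L^\infty(B_s(x))}+s^\gamma\|H_j\|_p\big)
\]
whenever $B_s(x)\subset B_{2/3}$ and $s\le\frac1{16}$. On such balls we use the interpolation inequality
\[
\|Du\|_{L^\infty}\le t\,s^\gamma[Du]_{C^{0,\gamma}}+C_t\,s^{-1-m/2}\|u\|_{L^2},\qquad t>0 .
\]
With the standard absorption lemma \cite[Section 2.8]{Simon}, this yields
\[
\|u_j\|_{C^{1,\gamma}(B_{3/5})}\le C\big(\|u_j\|_{L^2(B_{2/3})}+\|H_j\|_p\big)\le C\mathcal E_j ,
\]
with $C$ independent of $j$.

It remains to undo the normalization. The maps $L_j$ converge and send $S$ isometrically onto the original planes, while $u_j\to0$ in $C^1$. By the inverse function theorem, the image of the graph of $u_j$ contains an orthogonal graph over $P_j\cap\BB_{1/2}$, with $C^{1,\gamma}$ norm at most $C\mathcal E_j$. By the Hausdorff convergence, it coincides with $\spt\|V_j\|$ in $\BB_{1/2}$. This contradicts the choice of the sequence.
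\end{proof}

\begin{Cor}
Let $\Psi$ satisfy (E1) or (E2). Let $V$ be a rectifiable varifold with $\theta\ge1$ and $\Psi$-mean curvature in $L^p_{\rm loc}$. Then $\spt\|V\|$ is a $C^{1,\gamma}$ submanifold near $\|V\|$-a.e. point where $\theta<2$. The set of regular points is relatively open and dense in $\spt\|V\|$.
\end{Cor}

\begin{proof}
At $\|V\|$-a.e. $z$ the blow-ups converge to a plane with multiplicity $\theta(z)$. If $\theta(z)<2$, Theorem \ref{A} applies at a small scale. For the density, restrict $V$ to any open set meeting the support and divide the multiplicity by its essential infimum there. The first part then provides regular points in that set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\Sigma$ be the complement of the largest open set on which $u$ is locally $C^{1,\gamma}$. We claim that there is $c=c(\Psi,p,L)>0$ such that, if $\Omega=B_1$ and $\|H\|_p\le c$, then $B_1\setminus\Sigma$ contains a ball of radius $c$.

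Otherwise take counterexamples $u_j$ with constants $c_j\to0$. Up to additive constants and a subsequence, they converge uniformly to a Lipschitz map. Rescale around a differentiability point of the limit, with radii $r_j\to0$. If $r_j$ tends to zero slowly enough, then $c_j/r_j\to0$, and the rescaled maps, normalized to vanish at the origin, converge locally uniformly to a linear map $X$.

By Lemma \ref{l:plane}, the rescaled graphs converge in $\BB_1$ to $\theta_0\llbracket T_X\cap\BB_1\rrbracket$. In particular the gradients converge to $X$ in measure near the origin, and so $\theta_0=1$. By Theorem \ref{A}, for large $j$ the graphs are $C^{1,\gamma}$ submanifolds in $\BB_{1/2}$, with tangent planes close to $T_X$. Thus the rescaled maps are $C^{1,\gamma}$ on a fixed ball. This contradicts $c_j/r_j\to0$ and proves the claim.

By scaling, the claim applies to all sufficiently small balls in $\Omega$. Hence there is $k=k(m,c)$ such that every small dyadic cube in $\Omega$ has a descendant of generation $k$ that misses $\Sigma$. Iterating, we get $\dim_{\mathcal H}\Sigma\le k^{-1}\log_2(2^{km}-1)<m$.
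\end{proof}

\begin{remark}\label{r:LH}
Condition (LH) is necessary for \eqref{mainest}. Let $\Psi\in C^2$ satisfy (AC) and violate (LH) at some plane, and choose orthonormal coordinates in which this plane is $S$. Since (AC) implies polyconvexity \cite[Theorem 1.16]{DLY}, $\bA=D^2F_\Psi(0)$ is nonnegative on rank one matrices. So there are unit vectors $v,\xi$ with $\bA(v\otimes\xi)\xi=0$. Let $w:\R\to\R$ be smooth with $w(0)=0$. By \eqref{chart}, the graph of $t\,w((x,\xi))v$ has $\Psi$-mean curvature $o(t)$ as $t\to0$, uniformly in $\BB_1$. Then \eqref{mainest} would give $|w'(0)|\le C\|w\|_{L^\infty(-1,1)}$ for all such $w$, which is false.
\end{remark}

\section{Example: integrands depending on the K\"ahler angle}\label{s:ex}

In this section $m=n=2$ and $\omega=dx^1\wedge dx^2+dy^1\wedge dy^2$. We will check (AC) through the scalar atomic condition of \cite{DRT}. In the present dimensions it reads
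\begin{equation}\label{SAC}
2\Psi(T)\Psi(T')-\tr\big(B_\Psi(T)B_\Psi(T')\big)>0\qquad\text{for all }T\ne T',
\end{equation}
and it implies (AC) by \cite[Proposition 3.5]{DRT}.

\begin{lemma}\label{l:SAC}
The integrand $\Psi=\Psi_1$ satisfies \eqref{SAC}.
\end{lemma}

\begin{proof}
Identify $\R^4$ with the quaternions, and let $L_a,R_a$ denote left and right multiplication by $a$. Then $\omega(v,w)=(L_iv,w)$ and $\tr(L_aR_b)=4\re a\re b$.

Let $v_1,v_2$ be an orthonormal basis of $T$, and set $J:=v_2\otimes v_1-v_1\otimes v_2$. Then $J=\frac12(L_a+R_b)$, where $a=v_2\bar v_1$ and $b=\bar v_1v_2$ are unit imaginary quaternions. Moreover
\[
T=-J^2=-L_aJ,\qquad x:=\omega(v_1,v_2)=(a,i).
\]
Deform the basis by $\id+tM$. At $t=0$ the derivative of $|v_1\wedge v_2|$ is $\langle T,M\rangle$, and that of $\omega(v_1,v_2)$ is $-\langle L_iJ,M\rangle$. Hence, with $c:=a+xi$,
\[
\Psi(T)B_\Psi(T)=T-xL_iJ=-\tfrac12L_c(L_a+R_b),\qquad\Psi(T)^2=1+x^2 .
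\]
Use primes for the quantities associated with $T'$, and let $s=(a,a')$. We have $(c,c')=s+3xx'$ and $ca=-(1+x^2)+x\,i\times a$. Therefore
\begin{align*}
\Psi(T)\Psi(T')\tr\big(B_\Psi(T)B_\Psi(T')\big)&=\re(cac'a')+(c,c')(b,b')\\
&=(1+x^2)(1+x'^2)-xx'(s-xx')+(s+3xx')(b,b').
\end{align*}
So the left side of \eqref{SAC}, multiplied by $\Psi(T)\Psi(T')$, equals
\[
(1-s)(1-xx')+(x-x')^2+(s+3xx')\big(1-(b,b')\big).
\]
Reversing the orientation of $T'$ changes the signs of $a'$ and $b'$, so we may assume $s+3xx'\ge0$. All three terms are then nonnegative. If the first vanishes, then $a=a'$, and so $s+3xx'>0$. If the third vanishes as well, then $b=b'$, and $T=T'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By Lemma \ref{l:SAC}, $\Psi_1$ satisfies (AC). It is the restriction of a Euclidean norm on $\Lambda_2(\R^4)$. Such a norm has positive second derivative along every line that misses the origin, and this gives (LH).

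In the chart $X\mapsto T_X$, the function $F=F_{\Psi_\lambda}$ is
\[
F(X)=\sqrt{1+|X|^2+(\det X)^2+\lambda(1+\det X)^2}.
\]
Let $X_t=\operatorname{diag}(t,-t)$. Its cofactor matrix is $-X_t$, and so
\begin{equation}\label{DF}
F(X_t)DF(X_t)=\big(1-\lambda+(1+\lambda)t^2\big)X_t .
\end{equation}

Let $\lambda=1$. By \eqref{chart} and \eqref{DF}, the upper right block of $B_{\Psi_1}(T_{X_t})$ is odd in $t$, and the lower right block is $O(t^4)$. For every matrix $\Lambda$ with $\Lambda S=0$ we get
\[
\langle B_{\Psi_1}(T_{X_t})+B_{\Psi_1}(T_{X_{-t}}),\Lambda\rangle=O(t^4).
\]
(QEC) would require this quantity to be at least $ct^2$ for some such $\Lambda$. So (QEC) fails.

Let $\lambda>1$ and $t^2=\frac{\lambda-1}{\lambda+1}$. By \eqref{DF}, $DF$ vanishes both at $0$ and at $X_t$. By \eqref{chart}, the last two rows of $B_{\Psi_\lambda}(S)+B_{\Psi_\lambda}(T_{X_t})$ are zero. The kernel of this matrix has dimension at least $2$, while $T_{X_t}\ne S$. So (AC) fails.
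\end{proof}

\end{document}
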